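\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{re}[teo]{Remark}
\numberwithin{equation}{section}

\title{An uncountable spectrum for the Dirichlet $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\ge2$ and $p\in(1,2)$ we construct a bounded domain $\Omega\subset\R^N$ in which the problem
\[
-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W^{1,p}_0(\Omega),
\]
has a Cantor set of eigenvalues. The construction also gives smooth domains in which the fractional $p$-Laplacian, of order $s$ close to $1$, has eigenvalues outside the Ljusternik--Schnirelmann sequence.
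\end{abstract}

\section{Introduction}

In any bounded open set, the Dirichlet eigenvalues of the Laplacian form a sequence that tends to infinity. It is an old question whether the same is true for the $p$-Laplacian
\[
\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u),\qquad p\ne2,
\]
in dimension $N\ge2$; see \cite{Lin}. Even the countability of the spectrum has been in doubt. Lindgren and Lindqvist \cite{LL} raise this problem for the $p$-Laplacian and for its fractional version, and regard it as probably the hardest one in the subject.

We show that the answer for the $p$-Laplacian is negative for every $p\in(1,2)$ and every $N\ge 2$.

\subsection{Statements of the main results}

Let $\Omega\subset\R^N$ be a bounded open set. A number $\lambda$ is an eigenvalue if there is $u\in W^{1,p}_0(\Omega)\setminus\{0\}$ such that
\begin{equation}\label{eq:eig}
\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla\zeta=\lambda\int_\Omega|u|^{p-2}u\zeta
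\qquad\text{for all }\zeta\in W^{1,p}_0(\Omega).
\end{equation}
The set of eigenvalues is closed \cite{Lin}. The $p$-capacity $\capa(K)$ of a compact set $K$ is the infimum of $\|\chi\|_{W^{1,p}}^p$ over all $\chi\in C_c^\infty(\R^N;[0,1])$ equal to $1$ near $K$. Throughout, $D=\{x\in\R^N:1<|x|<2\}$.

\begin{teo}\label{teo:main}
Let $N\ge2$ and $1<p<2$. There is a connected open set $\Omega\subset D$ such that the set of eigenvalues of \eqref{eq:eig} contains a Cantor set. The set $D\setminus\Omega$ is compact, and it consists of countably many disjoint closed balls and a compact set of zero $p$-capacity.
\end{teo}

\begin{re}
In particular the spectrum of $\Omega$ is not discrete, and no sequence of minimax values exhausts it. The equation contains no weight and no potential.
\end{re}

For $s\in(0,1)$ and $w$ vanishing outside $\Omega$, put
\[
E_s(w)=c_{N,p}(1-s)\int_{\R^{2N}}\frac{|w(x)-w(y)|^p}{|x-y|^{N+sp}}\,dx\,dy ,
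\]
where $c_{N,p}$ is chosen so that $E_s(w)\to E_1(w)=\int|\nabla w|^p$ as $s\to1$ for smooth $w$. The eigenvalues of $(-\Delta_p)^s$ are the critical values of $E_s$ on $\{\|w\|_p=1\}$. The $k$-th Ljusternik--Schnirelmann eigenvalue is the infimum of $\max_AE_s$ over the compact symmetric subsets $A$ of this sphere with genus at least $k$.

\begin{teo}\label{teo:frac}
Let $N\ge2$ and $1<p<2$. There are $\Lambda$ and $k_0$ with the following property. For every $n$ there are a smooth domain $\Omega_n\subset D$ and $s_n<1$ such that, for $s\in(s_n,1]$, the operator $(-\Delta_p)^s$ has at least $2^n$ distinct eigenvalues in $\Omega_n$ below $\Lambda$. At most $k_0$ of them are Ljusternik--Schnirelmann eigenvalues.
\end{teo}

We turn to earlier work. The first eigenvalue of \eqref{eq:eig} is simple and isolated, and the spectrum of an interval is a sequence; see \cite{Lin}, and \cite{LL,BP} for the first two fractional eigenvalues. Binding and Rynne \cite{BR} found nonvariational eigenvalues for periodic and Neumann problems with a potential; see also \cite{DT}. Brasco and Franzina \cite{BF} found a nondiscrete spectrum for a nonhomogeneous problem, in a set with infinitely many components. For \eqref{eq:eig} itself, the closest result we know is Bobkov's \cite{Bo}: for $p>2$ close to $2$, some rectangles have an eigenvalue outside the Ljusternik--Schnirelmann sequence. None of these results decides whether the spectrum of \eqref{eq:eig} is countable.

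Two of our tools resemble those with which Del Pezzo and Quaas \cite{DQ} bound a weak supersolution from below: a logarithmic lemma, obtained by testing with a negative power of $u+h$ as in \cite{DKP}, and Hopf's lemma. We use their local forms, which are classical, for a different purpose. For $p<2$, the linearization of \eqref{eq:eig} contains the singular weight $|u|^{p-2}$. Hopf's lemma makes this weight a compact perturbation in each smooth domain. The logarithmic lemma (Lemma \ref{lem:log}) makes the compactness independent of the domain, so that information on the second variation survives when many small holes are made.

The same weight creates the eigenvalues. A potential of height $t^{1-p}$ on the layer $\{|u|<t\}$ has mass of order $t^{2-p}$, so it is a small perturbation of the equation. After multiplication by $|u|^{p-2}$ it has mass of order one, so it can change the Morse index. A degree count then shows that one eigenfunction has split into at least three, and two of these can be split again (Section \ref{sec:split}). After each round we replace the potential by holes, following Cioranescu and Murat \cite{CM} (Section \ref{sec:holes}). The weighted space in which we linearize is taken from Tak\'a\v{c} \cite{Ta}, and the transversality argument is modeled on Uhlenbeck's \cite{Uh}.

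The method needs $p<2$ and infinitely many holes. We do not decide whether the spectrum is countable for $p>2$, for smooth domains, or for a fixed $s<1$.

\section{Preliminaries}

From now on $N\ge2$ and $1<p<2$. We write $J(t)=|t|^{p-2}t$ and $u_\pm=\max\{\pm u,0\}$, and functions are extended by zero. A \emph{perforated annulus} is $D$ minus finitely many disjoint closed balls contained in $D$. It is smooth and connected. Until the proof of Theorem \ref{teo:main}, $\Omega$ denotes such a set. A \emph{potential} is a nonnegative function in $L^\infty(D)$.

Fix $\alpha=\frac12\min\{p-1,2-p\}$, and fix $q>N$ such that
\begin{equation}\label{eq:q}
(N+p-2)(1-1/q)\ge N-1+\alpha .
\end{equation}
For a function or measure $\mu$ on $\overline D$, let
\[
[\mu]_\beta=\sup_{x\in\R^N,\ 0<r\le1}r^{1-N-\beta}|\mu|(B_r(x)),
\]
and let $\|\mu\|_{-1}$ be its norm in the dual of $W_0^{1,q'}(\Omega)$. We shall use the following known facts.

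\begin{enumerate}
\item[(K1)] \emph{Traces} \cite{MZ}. For $\zeta\in C_c^\infty(D)$ one has $\int|\zeta|\,d|\mu|\le C[\mu]_0\|\nabla\zeta\|_1$. Hence
\[
\|\mu\|_{-1}\le C[\mu]_0,\qquad \int\phi^2\,d|\mu|\le C[\mu]_0\|\phi\|_2\|\nabla\phi\|_2\quad(\phi\in H^1_0(D)).
\]
Consequently, if $0\le\mu_k\wto\mu$ with $[\mu_k]_0$ bounded, and $\phi_k\wto\phi$ in $H_0^1(D)$, then $\|\phi_k-\phi\|_{L^2(\mu_k)}\to0$ and $\int\phi_k^j\,d\mu_k\to\int\phi^j\,d\mu$ for $j=1,2$.

\item[(K2)] \emph{Stampacchia's estimate} \cite{LU}. Let $\psi\in H^1_0(\Omega)$. If $c\int|\nabla\zeta|^2\le\int f\zeta$ for $\zeta=\pm(\pm\psi-l)_+$ and all $l\ge0$, then $\|\psi\|_\infty+\|\nabla\psi\|_2\le C\|f\|_{-1}$.

\item[(K3)] \emph{Regularity} \cite{Lie}. If $w\in W^{1,p}_0(\Omega)$ is bounded and $-\Delta_pw=f$, then $w$ is bounded in $C^{1,\beta}(\overline\Omega)$, for some $\beta>0$, in terms of $\Omega$, $\|w\|_\infty$ and $[f]_\alpha$. The corresponding local estimates also hold. To apply \cite{Lie}, write $f=\operatorname{div}F$ with $F$ the gradient of the Newtonian potential, so that $\|F\|_{C^\alpha}\le C[f]_\alpha$.

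\item[(K4)] \emph{Strong minimum principle and Hopf's lemma} \cite{Va}. Let $G$ be a domain and $0\le u\in C^1(\overline G)$, with $u\not\equiv0$ and $\Delta_pu$ bounded and nonpositive. Then $u>0$ in $G$. Moreover $\nabla u\neq0$ at every zero of $u$ on $\partial G$ at which $G$ has an interior tangent ball.

\item[(K5)] \emph{Mean values.} Let $1\le\kappa<N$ and let $B$ be a ball or cube centered at $x$ and containing $B_{2r}(x)$. Let $S$ be either $\partial B_r(x)$, or $\Sigma\cap B_r(x)$ with $\Sigma$ a fixed compact $C^1$ hypersurface through $x$ and $r$ small. If $\phi_B$ is the mean of $\phi$ over $B$, then
\[
r^{1-N}\int_S|\phi-\phi_B|^\kappa\le Cr^{\kappa-N}\int_B|\nabla\phi|^\kappa .
\]
This follows from the trace inequality in $B_{2r}(x)$ and the Sobolev--Poincar\'e inequality in $B$.

\item[(K6)] \emph{Degree} \cite{GD}. Let $\U$ be a bounded open subset of a Banach space. Let $\Phi_k,\Phi$ be continuous maps of $\overline\U$ into one compact set, with $\Phi_k(v_k)\to\Phi(v)$ whenever $v_k\to v$. Then fixed points of $\Phi_k$ subconverge to fixed points of $\Phi$. If $\Phi$ has none on $\partial\U$, then for large $k$ neither has $\Phi_k$, and the linear homotopy gives $\deg(I-\Phi_k,\U,0)=\deg(I-\Phi,\U,0)$.
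\end{enumerate}

It is convenient to encode the eigenvalue in the size of the eigenfunction. We put $\lambda(v)=\int_D|v|^p$ and call $u$ a \emph{solution for $(\Omega,V)$} if
\begin{equation}\label{eq:P}
-\Delta_pu+VJ(u)=\lambda(u)J(u),\qquad u\in W^{1,p}_0(\Omega).
\end{equation}
Solutions are bounded. They are the fixed points of the map $\Phi_{\Omega,V}\colon L^q(D)\to L^q(D)$ that sends $v$ to the solution $w\in W_0^{1,p}(\Omega)$ of
\[
-\Delta_pw+VJ(w)=\lambda(v)J(v).
\]
As $V\ge0$ and $q>N$, the usual truncation argument bounds $w$ in $W^{1,p}_0(D)\cap L^\infty$ in terms of $\|v\|_q$ alone. So all these maps send a given bounded set into one compact set. We write $\deg_{\Omega,V}(\U)=\deg(I-\Phi_{\Omega,V},\U,0)$. The \emph{index} of an isolated solution is the degree of a small ball around it.

We say that potentials $V_k$ converge \emph{tamely} to a potential $V$ if $V_k\to V$ in $L^1$ and $[V_k]_\alpha$ is bounded. By (K3) and uniqueness, in that case
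\begin{equation}\label{eq:tame}
v_k\to v\ \text{in }L^q\quad\Longrightarrow\quad\Phi_{\Omega,V_k}(v_k)\to\Phi_{\Omega,V}(v)\ \text{in }C^1(\overline\Omega).
\end{equation}

\subsection{Regular solutions}

A solution $u$ is \emph{regular} if it changes sign and $|u|+|\nabla u|>0$ on $\overline\Omega$. Then $\Sigma_u=\{x\in\Omega:u(x)=0\}$ is a compact $C^1$ hypersurface, on which we place the measure $\sigma_u=|\nabla u|^{-1}\mathcal H^{N-1}$. Near each of its zeros in $\overline\Omega$, $u$ has a positive derivative in some fixed direction. Hence, for $r\le1$ and $0<\beta<1$,
\begin{equation}\label{eq:layer}
|\{|u|<t\}\cap\Omega\cap B_r|\le Ctr^{N-1},\qquad \int_{\Omega\cap B_r}|u|^{-\beta}\le C_\beta r^{N-\beta}.
\end{equation}
If solutions $u_k$ tend to $u$ in $C^1$, these bounds are uniform for large $k$. Moreover $|u_k|^{p-2}\to|u|^{p-2}$ in $L^1(\Omega)$, and $\sigma_{u_k}\wto\sigma_u$ with $[\sigma_{u_k}]_0$ bounded. All these statements are local.

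Let $A(\xi)$ be the derivative of $\xi\mapsto|\xi|^{p-2}\xi$, and let $\bar A(\xi,\xi')=\int_0^1A(\xi+\theta(\xi'-\xi))\,d\theta$. Then $A(\xi)\xi=(p-1)|\xi|^{p-2}\xi$ and
\begin{equation}\label{eq:A}
c(|\xi|+|\xi'|)^{p-2}I\le\bar A(\xi,\xi')\le C(|\xi|+|\xi'|)^{p-2}I,\qquad |J(t')-J(t)|\le C|t|^{p-2}|t'-t| .
\end{equation}
We agree that $A(0)0=0$ and that $A(0)X\cdot X=\infty$ for $X\ne0$.

\begin{lem}\label{lem:lsc}
If $\xi_k,\xi_k'\to\xi$ a.e.\ in $E\subset D$ and $X_k\wto X$ in $L^1(E)$, then
\[
\int_EA(\xi)X\cdot X\le\liminf_k\int_E\bar A(\xi_k,\xi_k')X_k\cdot X_k .
\]
\end{lem}

\begin{proof}
Put $A^{-1}(0)=0$. The matrices $A_n=(A^{-1}+I/n)^{-1}$ are bounded and continuous on $\R^N$, and they increase to $A$. The inequality holds for $A_n$, because $\bar A_n(\xi_k,\xi_k')^{1/2}X_k\wto A_n(\xi)^{1/2}X$. Now let $n\to\infty$.
\end{proof}

Let $u$ be a regular solution for $(\Omega,V)$. The space
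\[
H_u=\Big\{\phi\in H^1_0(\Omega):\int_\Omega A(\nabla u)\nabla\phi\cdot\nabla\phi<\infty\Big\}
\]
is a Hilbert space. It embeds in $H_0^1(\Omega)$, since $p<2$ and $\nabla u$ is bounded. It contains $u_\pm$ and all smooth functions supported near $\Sigma_u$, and its bounded elements are dense by truncation. For continuous $m\ge0$ we define
\begin{align*}
a(\phi,\zeta)&=\int_\Omega A(\nabla u)\nabla\phi\cdot\nabla\zeta+(p-1)\int_\Omega V|u|^{p-2}\phi\zeta,\\
b(\phi,\zeta)&=(p-1)\lambda(u)\int_\Omega|u|^{p-2}\phi\zeta+p\int_\Omega J(u)\phi\int_\Omega J(u)\zeta,\\
Q_{u,m}(\phi,\zeta)&=a(\phi,\zeta)-b(\phi,\zeta)+\int m\phi\zeta\,d\sigma_u .
\end{align*}
We write $Q_{u,m}(\phi)=Q_{u,m}(\phi,\phi)$. The form $Q_u=Q_{u,0}$ is the linearization of \eqref{eq:P}.

By (K1) and \eqref{eq:layer}, the terms without gradients are weakly continuous on $H_u$, and $Q_{u,m}+C\|\cdot\|_2^2$ is coercive. So $Q_{u,m}$ has eigenvalues $\nu_1(u,m)\le\nu_2(u,m)\le\dots\to\infty$ relative to the $L^2$ norm. Its \emph{Morse index} is the number of negative ones. We call $u$ \emph{nondegenerate} if $\ker Q_u=\{0\}$. Equation \eqref{eq:P} gives
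\begin{equation}\label{eq:Qu}
Q_{u,m}(\phi,u)=-p\lambda(u)\int J(u)\phi,\qquad
Q_{u,m}(z)=-p\Big(\int J(u)z\Big)^2\ \text{ for }z\in\operatorname{span}\{u_+,u_-\}.
\end{equation}

\begin{lem}\label{lem:nu2}
One always has $\nu_2(u,m)<0$.
\end{lem}

\begin{proof}
Suppose $\nu_2\ge0$. Take $z=c_1u+c_2u_+\neq0$ orthogonal to the first eigenfunction. By \eqref{eq:Qu}, $z\in\ker Q_{u,m}$ and $\int J(u)z=0$, so $c_2\ne0$. Let $\zeta$ be smooth, supported near $\Sigma_u$ and positive on it. Testing \eqref{eq:P} with $\zeta\min\{u_+/\eps,1\}$ and letting $\eps\to0$, we find
\[
Q_{u,m}(z,\zeta)=-c_2(p-1)\int_{\Sigma_u}|\nabla u|^{p-1}\zeta\,d\mathcal H^{N-1}\ne0 ,
\]
a contradiction.
\end{proof}

The next formula is a form of Picone's identity. The potential does not appear on its right-hand side.

\begin{lem}\label{lem:picone}
Let $\chi\in C^\infty(\R^N;[0,1])$ satisfy $(1-\chi)V=0$, and let $\phi\in H_u$. Assume that $\chi=0$ near $\Sigma_u$ or that $\phi=0$ on $\Sigma_u$. With $A=A(\nabla u)$ and $X=\nabla\phi-\phi\nabla u/u$,
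\begin{align*}
Q_u(\phi)={}&\int\chi\,AX\cdot X+\int(1-\chi)A\nabla\phi\cdot\nabla\phi-\int\frac{\phi^2}{u}A\nabla u\cdot\nabla\chi\\
&-(p-1)\lambda(u)\int(1-\chi)|u|^{p-2}\phi^2-p\Big(\int J(u)\phi\Big)^2 .
\end{align*}
\end{lem}

\begin{proof}
Since $u$ is regular, Hardy's inequality gives $\phi/u\in L^2(\Omega\cap\supp\chi)$. Thus $\chi\phi^2/u\in W^{1,1}_0(\Omega)$. As $\nabla u$ is bounded, we may test \eqref{eq:P} with this function. The formula then follows from
$AX\cdot X=A\nabla\phi\cdot\nabla\phi-A\nabla u\cdot\nabla(\phi^2/u)$.
\end{proof}

\section{An index formula}

In this section $u$ is a regular solution for $(\Omega,V)$, and $Y=L^q(\Omega,|u|^{p-2}dx)$. This space embeds in $L^q(D)$, and bounded subsets of $H_0^1(\Omega)\cap L^\infty$ are relatively compact in it. By H\"older's inequality, \eqref{eq:layer} and \eqref{eq:q},
\begin{equation}\label{eq:Y}
\big[\,|u|^{p-2}\phi\,\big]_0\le C\|\phi\|_Y .
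\end{equation}

\begin{lem}\label{lem:lin}
Let $0<t_k\to0$, and let $V_k\to V$ tamely with $\|(V_k-V)J(u)\|_{-1}\le Ct_k$. For $\phi_k$ bounded in $Y$, put
\[
w_k=\Phi_{\Omega,V_k}(u+t_k\phi_k),\qquad\psi_k=(w_k-u)/t_k .
\]
\begin{enumerate}
\item[(a)] The sequence $\psi_k$ is bounded in $H^1_0(\Omega)\cap L^\infty$.
\item[(b)] If $\phi_k\to\phi$ and $\psi_k\to\psi$ in $Y$, then $\psi\in H_u$, and for every bounded $\zeta\in H_u$
\[
a(\psi,\zeta)+\lim_k\frac1{t_k}\int(V_k-V)J(w_k)\zeta=b(\phi,\zeta).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:tame}, $w_k\to u$ in $C^1$. Hence $A_k=\bar A(\nabla u,\nabla w_k)\ge cI$. Subtracting the two equations, we get
\begin{equation}\label{eq:diff}
-\operatorname{div}(A_k\nabla\psi_k)+V_k\frac{J(w_k)-J(u)}{t_k}=g_k-\frac{(V_k-V)J(u)}{t_k},
\end{equation}
where $t_kg_k=\lambda(u+t_k\phi_k)J(u+t_k\phi_k)-\lambda(u)J(u)$. By \eqref{eq:A}, $|g_k|\le C(1+|u|^{p-2}|\phi_k|)$. So, by \eqref{eq:Y}, the right-hand side of \eqref{eq:diff} is bounded in $\|\cdot\|_{-1}$. The second term on the left has the sign of $\psi_k$. Thus (K2) gives (a), and testing with $\psi_k$ gives $\int A_k\nabla\psi_k\cdot\nabla\psi_k\le C$.

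In (b), Lemma \ref{lem:lsc} shows that $\psi\in H_u$. The gradient of $\zeta$ vanishes a.e.\ outside $E=\{\nabla u\ne0\}$. In $L^2(E)$ we have
\[
A_k^{1/2}\nabla\psi_k\wto A(\nabla u)^{1/2}\nabla\psi,\qquad A_k^{1/2}\nabla\zeta\to A(\nabla u)^{1/2}\nabla\zeta .
\]
The first limit holds because the sequence is bounded and $A_k\to A(\nabla u)$ locally uniformly in $E$. The second holds by dominated convergence, since $A_k\le C|\nabla u|^{p-2}I$. By \eqref{eq:A} and dominated convergence, also $\int g_k\zeta\to b(\phi,\zeta)$ and $(J(w_k)-J(u))/t_k\to(p-1)|u|^{p-2}\psi$ in $L^1$. Testing \eqref{eq:diff} with $\zeta$ gives (b).
\end{proof}

\begin{lem}\label{lem:calm}
Let $u$ be nondegenerate. Let the potentials $V_k$ be uniformly bounded and tend to $V$ in $L^1$. If solutions $u_k$ for $(\Omega,V_k)$ tend to $u$ in $L^q$, then for large $k$
\[
\|u_k-u\|_\infty\le C\|(V_k-V)J(u)\|_{-1}.
\]
In particular $u$ is an isolated solution.
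\end{lem}

\begin{proof}
Both $e_k=\|(V_k-V)J(u)\|_{-1}$ and $t_k=\|u_k-u\|_Y$ tend to zero. Suppose that $e_k/t_k\to0$ along a subsequence. We apply Lemma \ref{lem:lin} with $\phi_k=\psi_k=(u_k-u)/t_k$. A further subsequence converges in $Y$ to some $\psi\ne0$. For bounded $\zeta\in H_u$,
\[
\frac1{t_k}\Big|\int(V_k-V)J(u_k)\zeta\Big|\le C\frac{e_k}{t_k}+C\int_\Omega|V_k-V|\,|u|^{p-2}\to0 .
\]
Hence $\psi\in\ker Q_u$, which is impossible. So $t_k\le Ce_k$ for large $k$. When $e_k>0$, we conclude by Lemma \ref{lem:lin}(a) with $e_k$ in place of $t_k$.
\end{proof}

We now show that a potential which is small in the tame sense can turn $Q_u$ into $Q_{u,m}$.

\begin{pro}\label{pro:index}
Let $0\le m\in C_c(\Omega)$, and suppose that $Q_{u,m}$ has trivial kernel and Morse index $i$. Put
\[
V_t=V+\tfrac12\,t^{1-p}\,m\,\mathbf 1_{\{|u|<t\}} .
\]
Then $V_t\to V$ tamely as $t\to0$. For small $t$ there is a bounded open set $\mathcal O_t\subset L^q(D)$, with no solution for $(\Omega,V_t)$ on its boundary, such that
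\[
\deg_{\Omega,V_t}(\mathcal O_t)=(-1)^i,\qquad\lim_{t\to0}\sup_{v\in\mathcal O_t}\|v-u\|_q=0 .
\]
In particular, taking $m=0$, a nondegenerate solution has index $\pm1$.
\end{pro}

\begin{proof}
We have $0\le V_t-V\le C|u|^{1-p}$. By \eqref{eq:layer} and $\alpha\le2-p$, $[V_t]_\alpha$ is bounded. Also $\|V_t-V\|_1\le Ct^{2-p}$ and $[(V_t-V)J(u)]_0\le Ct$. So the convergence is tame, and Lemma \ref{lem:lin} applies to the maps
\[
\Psi_t\colon Y\to Y,\qquad\Psi_t(\phi)=\big(\Phi_{\Omega,V_t}(u+t\phi)-u\big)/t .
\]
Let $G(y)=\frac12\int_{-1}^1J(z+y)\,dz$. This function is odd, increasing and $C^1$, and $G'(0)=1$. In the situation of Lemma \ref{lem:lin}(b),
\[
\frac1{t_k}\int(V_{t_k}-V)J(w_k)\zeta=\frac1{2t_k}\int_{\{|u|<t_k\}}mJ\Big(\frac u{t_k}+\psi_k\Big)\zeta\longrightarrow\int mG(\psi)\zeta\,d\sigma_u .
\]
Indeed, if $\psi_k=\psi$ and $\zeta$ are smooth, this follows from the coarea formula. The general case follows by approximation, because $J$ is H\"older continuous and (K1) applies uniformly to the measures $t_k^{-1}m\mathbf 1_{\{|u|<t_k\}}dx$.

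Therefore $\Psi_t$ converges, in the sense of (K6), to the map $\Psi_0$ that sends $\phi$ to the solution $\psi\in H_u$ of
\begin{equation}\label{eq:limit}
a(\psi,\zeta)+\int mG(\psi)\zeta\,d\sigma_u=b(\phi,\zeta)\qquad(\zeta\in H_u).
\end{equation}
This solution is unique since $G$ is increasing. By (K2), $\Psi_0$ is Lipschitz from $Y$ to $H_u\cap L^\infty$, and $\Psi_0(0)=0$. The maps $\phi\mapsto\Psi_0(r\phi)/r$ correspond to the nonlinearities $G(ry)/r$. As $r\to0$ they converge, again in the sense of (K6), to the compact linear operator $T$ obtained by putting $\psi$ in place of $G(\psi)$ in \eqref{eq:limit}.

The same formula defines a compact operator on $H_u$, symmetric for the scalar product $Q_{u,m}+b$. It has $i$ eigenvalues greater than $1$, and $1$ is not an eigenvalue. An eigenfunction $\psi$ with positive eigenvalue is bounded. Indeed, testing with $(\psi-l)_+$ and using (K1), we obtain
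\[
\int|\nabla(\psi-l)_+|^2\le C\int(\psi-l)_+^2+Cl^2|\{\psi>l\}|\qquad(l\ge1),
\]
and likewise for $-\psi$, so De Giorgi's lemma \cite[Chapter 2]{LU} applies. Since $T(Y)\subset H_u$, the positive eigenvalues of $T$ and their algebraic multiplicities are the same in $Y$ as in $H_u$.

By the Leray--Schauder formula, $I-T$ has degree $(-1)^i$ on the unit ball of $Y$. We apply (K6) twice, first fixing $r$ small and then taking $t$ small. It follows that $I-\Phi_{\Omega,V_t}$ has no zero on the boundary of $\{\|v-u\|_Y<rt\}$, and has degree $(-1)^i$ on this ball.

Finally, $\Phi_{\Omega,V_t}$ is continuous and compact from $L^q(D)$ to $Y$. So the solutions in that ball form a compact set, isolated in $L^q(D)$ from the other solutions. By the commutativity of the fixed point index \cite{GD}, its index is the same in both spaces. We take for $\mathcal O_t$ a small neighborhood of this set in $L^q(D)$.
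\end{proof}

\section{Splitting of eigenvalues}\label{sec:split}

To obtain an open set at the end of the construction, we must confine all future perturbations to a prescribed open set $R\subset D$. We say that a solution $u$ is \emph{$R$-pinnable} if it is regular, $\Sigma_u\cap R\ne\emptyset$, and
\[
\nu_3(u,m)>0\quad\text{for some }0\le m\in C_c(R).
\]
This inequality means that there is no three-dimensional subspace of $H_u$ on which $Q_{u,m}\le0$. By Lemma \ref{lem:nu2}, $Q_{u,m}$ then has trivial kernel and Morse index $2$.

An \emph{$R$-block} for $(\Omega,V)$ is a bounded open set $\U\subset L^q(D)$ such that there is no solution on $\partial\U$, every solution in $\U$ is $R$-pinnable, and $\deg_{\Omega,V}(\U)<0$. The solutions in a block form a nonempty compact subset of $C^1(\overline\Omega)$.

\begin{lem}\label{lem:stable}
Let $V_k\to V$ tamely. If solutions $u_k$ for $(\Omega,V_k)$ tend in $L^q$ to an $R$-pinnable solution $u$ for $(\Omega,V)$, then $u_k$ is $R$-pinnable for large $k$. Consequently, an $R$-block for $(\Omega,V)$ is an $R$-block of the same degree for $(\Omega,V_k)$ when $k$ is large.
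\end{lem}

\begin{proof}
The convergence holds in $C^1(\overline\Omega)$. So for large $k$, $u_k$ is regular and $\Sigma_{u_k}$ meets $R$. Let $\nu_3(u,m)>0$, and suppose that along a subsequence $Q_{u_k,m}\le0$ on the span of $L^2$-orthonormal functions $\phi_k^1,\phi_k^2,\phi_k^3$. By (K1) and \eqref{eq:layer}, these are bounded in $H^1_0$. So they subconverge weakly, and a.e., to orthonormal functions $\phi^j$.

We pass to the limit in $Q_{u_k,m}(\sum c_j\phi_k^j)\le0$. We use Lemma \ref{lem:lsc} for the gradient term, Fatou's lemma for the term with $V_k$, and (K1) for the others. This gives $\phi^j\in H_u$ and $Q_{u,m}\le0$ on their span, a contradiction. The last assertion follows from (K6).
\end{proof}

The next lemma serves as a substitute for unique continuation from $R$.

\begin{lem}\label{lem:visible}
Let $V_k\to V$ tamely. Let $v_k,v_k'$ be solutions for $(\Omega,V_k)$, both tending in $L^q$ to an $R$-pinnable solution $u$ for $(\Omega,V)$. Let $\|\phi_k\|_2=1$, where $\phi_k$ is a multiple of $v_k'-v_k$ if $v_k'\ne v_k$, and $\phi_k\in\ker Q_{v_k}$ if $v_k'=v_k$. Then a subsequence of $\phi_k$ converges in $L^2$ to a function that does not vanish identically in $R$.
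\end{lem}

\begin{proof}
Put $A_k=\bar A(\nabla v_k,\nabla v_k')$. Let $\rho_k$ and $J_k$ be the averages of $J'$ and of $pJ$ over the segment from $v_k$ to $v_k'$. In both cases,
\begin{equation}\label{eq:secant}
\int A_k\nabla\phi_k\cdot\nabla\zeta+\int(V_k-\lambda(v_k'))\rho_k\phi_k\zeta=\int J_k\phi_k\int J(v_k)\zeta
\end{equation}
for $\zeta=\phi_k$ and $\zeta=(v_k)_\pm$. Here $0\le\rho_k\le C|v_k|^{p-2}$ and $\rho_k\to(p-1)|u|^{p-2}$ in $L^1$.

Take $\zeta=\phi_k$. As in Lemma \ref{lem:stable}, $\phi_k$ subconverges weakly in $H^1_0$ to some $\phi\in H_u$ with $\|\phi\|_2=1$ and $Q_u(\phi)\le0$.

Next take $\zeta=(v_k)_\pm$. By \eqref{eq:A}, $A_k\nabla(v_k)_\pm\to A(\nabla u)\nabla u_\pm$ and $\rho_k(v_k)_\pm\to(p-1)|u|^{p-2}u_\pm$, boundedly and a.e. Using (K1) for the term with $V_k$, we get $Q_u(\phi,u_\pm)=0$.

Suppose that $\phi=0$ in $R$. Then $\phi,u_+,u_-$ are linearly independent, since $u$ changes sign in $R$. By \eqref{eq:Qu}, $Q_{u,m}=Q_u\le0$ on their span for all $0\le m\in C_c(R)$. This contradicts the assumption on $u$.
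\end{proof}

\begin{lem}\label{lem:sard}
Let $R\subset\Omega$, and let finitely many $R$-blocks for $(\Omega,V)$ be given. There is $0\le W\in C_c(R)$, with $\|W\|_\infty$ as small as we wish, such that all solutions for $(\Omega,V+W)$ in these blocks are nondegenerate.
\end{lem}

\begin{proof}
Choose nonnegative $W_1,W_2,\ldots\in C_c(R)$ whose span is dense in $L^2(R)$. We claim that there is $n$ with the following property: if $\|V'-V\|_\infty<1/n$ and $v$ is a solution for $(\Omega,V')$ in one of the blocks, then $v$ is regular and the map
\begin{equation}\label{eq:transv}
\ker Q_v\ni\phi\longmapsto\Big(\int W_jJ(v)\phi\Big)_{j\le n}\in\R^n
\end{equation}
is injective. Regularity follows from Lemma \ref{lem:stable}. If injectivity failed for arbitrarily large $n$, we would get solutions $v_n$ subconverging to an $R$-pinnable $u$, and normalized elements of $\ker Q_{v_n}$ whose limits $\phi$ satisfy $\int W_jJ(u)\phi=0$ for all $j$. Then $\phi=0$ in $R$, against Lemma \ref{lem:visible}.

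For small $\eta>0$, let $\mathcal S\subset\R^n\times L^q(D)$ be the set of pairs $z=(\tau,v)$ such that $\tau\in(0,\eta)^n$ and $v$ is a solution for $(\Omega,V+\sum\tau_jW_j)$ in one of the blocks. Let $\pi$ be the projection onto $\R^n$, and let
\[
T_z=\Big\{(\theta,\psi)\in\R^n\times (H_v\cap L^q):\ Q_v(\psi,\zeta)+\sum_j\theta_j\int W_jJ(v)\zeta=0\ \text{ for all }\zeta\in H_v\Big\}.
\]
Put $d=\dim\ker Q_v$. Taking $\zeta\in\ker Q_v$ and using \eqref{eq:transv}, we see that $\dim\pi T_z\le n-d$. Hence $\dim T_z\le n$.

Let $z_k=(\tau^k,v_k)\to z$ in $\mathcal S$, with $z_k\neq z$. Apply Lemma \ref{lem:lin} at $v$, with $t_k=|\tau^k-\tau|+\|v_k-v\|_Y$. It shows that
\begin{equation}\label{eq:tangent}
\frac{z_k-z}{\|z_k-z\|}\ \text{ subconverges to a unit vector of }T_z .
\end{equation}

Let $\mathcal S_0$ be the set of $z\in\mathcal S$ with $d\ge1$. It suffices to show that $\pi\mathcal S_0$ has measure zero. Fix a countable dense family of bounded linear maps $\ell\colon\R^n\times L^q\to\R^n$. For each $z$, one of them is injective on $T_z$. By \eqref{eq:tangent}, there is then an integer $j$ such that $\|z'-z\|\le j|\ell(z'-z)|$ for all $z'\in\mathcal S$ with $\|z'-z\|<1/j$. By separability, $\mathcal S_0$ is a countable union of sets $E$ on each of which some $\ell$ has a Lipschitz inverse.

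Extend $\pi\circ\ell^{-1}$ from $\ell(E)$ to a Lipschitz map $f\colon\R^n\to\R^n$. Almost every point $\ell(z)$ of $\ell(E)$ is a point of outer density one at which $f$ is differentiable. At such a point every direction is a limit of secant directions of $\ell(E)$. So, by \eqref{eq:tangent}, the range of $Df$ lies in $\pi T_z\ne\R^n$. By the area formula, $\pi E=f(\ell(E))$ has measure zero.
\end{proof}

After the perturbation of Lemma \ref{lem:sard}, each block contains finitely many solutions, all of index $\pm1$. So a block of degree $-k$ contains at least $k$ nondegenerate solutions of index $-1$.

\begin{pro}\label{pro:split}
Let $R\subset\Omega$, and let $\U$ be one of finitely many $R$-blocks for $(\Omega,V)$. There is a potential $V'$, with $V'-V$ compactly supported in $R$, such that all these sets are $R$-blocks for $(\Omega,V')$, and $\U$ contains two $R$-blocks $\U_0,\U_1$ for $(\Omega,V')$ with
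\[
\overline{\lambda(\U_0)}\cap\overline{\lambda(\U_1)}=\emptyset .
\]
\end{pro}

\begin{proof}
Each perturbation below is taken so small that, by Lemma \ref{lem:stable}, it preserves the blocks already present.

By Lemma \ref{lem:sard}, we may assume that $\U$ contains a nondegenerate solution $u$ of index $-1$. Let $\mathcal B\subset\U$ be a ball around $u$ whose closure contains no other solution. Take $0\le m\in C_c(R)$ with $\nu_3(u,m)>0$, and let $V_t$ and $\mathcal O_t$ be given by Proposition \ref{pro:index}. Here $i=2$, so for small $t$
\[
\deg_{\Omega,V_t}(\mathcal B)=-1,\qquad\deg_{\Omega,V_t}(\mathcal O_t)=+1 .
\]
Thus $\mathcal B\setminus\overline{\mathcal O_t}$ is an $R$-block of degree $-2$. By Lemma \ref{lem:sard}, after adding to $V_t$ a potential of size at most $t$, this block contains two distinct nondegenerate solutions $v_t,v_t'$ of index $-1$.

Both tend to $u$ in $C^1$ as $t\to0$. By Lemma \ref{lem:visible}, they do not coincide in $R$ when $t$ is small. Nor can $v_t=-v_t'$ hold on an open subset of $\Omega$, since $|u|+|\nabla u|>0$ on $\overline\Omega$. We fix such a $t$, call the potential $\widetilde V$, and call the two solutions $v,v'$. Then $|v|\not\equiv|v'|$ in $R$.

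If $\lambda(v)\ne\lambda(v')$, we take $V'=\widetilde V$ and small balls around $v$ and $v'$. Otherwise choose $0\le W\in C_c(R)$ with $\int W|v|^p\ne\int W|v'|^p$. Let $v_\eps$ be any solutions for $(\Omega,\widetilde V+\eps W)$ in a small fixed ball around $v$. By Lemmas \ref{lem:calm} and \ref{lem:lin}, $(v_\eps-v)/\eps$ tends to the solution $\psi$ of $Q_v(\psi,\zeta)=-\int WJ(v)\zeta$. Taking $\zeta=v$ and using \eqref{eq:Qu}, we get
\[
\lambda(v_\eps)=\lambda(v)+\frac{\eps}{\lambda(v)}\int W|v|^p+o(\eps).
\]
The same holds at $v'$. So for small $\eps$, the values of $\lambda$ at the solutions in the two balls lie in two open intervals with disjoint closures. We take $V'=\widetilde V+\eps W$ and intersect each ball with the preimage of its interval under $\lambda$.
\end{proof}

\section{A logarithmic lemma and perforated domains}\label{sec:holes}

We now replace the potential by holes. The constants in \eqref{eq:layer} are not controlled as the holes become finer. The following variant of the logarithmic lemma of \cite{DKP,DQ} takes their place.

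\begin{lem}\label{lem:log}
Let $G$ be a bounded open set, and let $u>0$ be a Lipschitz weak solution of $-\Delta_pu\ge0$ in $G$. For $\phi\in H^1_0(G)$ put $\mathcal E=\int_G|\nabla u|^{p-2}|\nabla\phi|^2$. Then
\[
\int_G|\nabla\log u|^p\,u^{p-2}\phi^2\le4\mathcal E,\qquad
\|u^{p-2}\phi^2\|_{L^{N/(N-1)}(G)}\le C_N\Big(\mathcal E+\int_Gu^{p-2}\phi^2\Big).
\]
\end{lem}

\begin{proof}
We may assume that $\mathcal E<\infty$ and, by truncation, that $\phi$ is bounded. For $h>0$ put $\rho=(u+h)^{p-2}\phi^2$ and $g=|\nabla u|/(u+h)$. Testing with $\phi^2/(u+h)$ gives
\[
\int g^p\rho\le2\int|\nabla u|^{p-1}\frac{|\phi||\nabla\phi|}{u+h}\le2\,\mathcal E^{1/2}\Big(\int g^p\rho\Big)^{1/2},
\]
so $\int g^p\rho\le4\mathcal E$. By Young's inequality, and since $0<2-p<1<p$,
\[
|\nabla\rho|\le g\rho+g^{2-p}\rho+|\nabla u|^{p-2}|\nabla\phi|^2\le2(1+g^p)\rho+|\nabla u|^{p-2}|\nabla\phi|^2 .
\]
We apply Sobolev's inequality to $\rho\in W^{1,1}_0(G)$ and let $h\to0$.
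\end{proof}

The next lemma is a version of the theorem of Cioranescu and Murat \cite{CM}; see \cite{AB} for $p\neq2$. We include a proof of the form we need.

\begin{lem}\label{lem:CM}
Let $V$ be a potential with compact support in $\Omega$. There are perforated annuli $\Omega_k\subset\Omega$, with $\Omega\setminus\Omega_k$ in the $1/k$-neighborhood of $\supp V$, with the following property. If $v_k\to v$ in $L^q$, then $w_k=\Phi_{\Omega_k,0}(v_k)$ tends to $\Phi_{\Omega,V}(v)$ in $L^q$, and the gradients converge in measure.
\end{lem}

\begin{proof}
Take a grid of cubes $P$ of side $d=d_k\to0$, and put $\rho=d^\gamma$ with $1<\gamma<N/(N-p)$. In each cube with $\int_PV>0$, let $B^P$ be the concentric ball of radius $\rho$. Remove from $\Omega$ the concentric closed ball whose variational $p$-capacity relative to $B^P$ equals $\int_PV$. This defines $\Omega_k$. The union $O_k$ of the balls $B^P$ has measure tending to zero.

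Let $e_k$ be $0$ in the new holes, $1$ outside $O_k$, and $p$-harmonic in between. Then $\int_P|\nabla e_k|^p=\int_PV$. Hence, for $\zeta\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:limsup}
\int|\nabla(e_k\zeta)|^p\to\int|\nabla\zeta|^p+\int V|\zeta|^p .
\end{equation}

Along a subsequence, $w_k\to w$ in $L^q$ and weakly in $W^{1,p}_0(\Omega)$. Let $s_P$ be the mean of $w_k$ over $\partial B^P$. Averaging over spheres gives $\int_{B^P}|\nabla w_k|^p\ge|s_P|^p\int_PV$. By (K5),
\[
\sum_Pd^N|s_P-(w_k)_P|^p\le Cd^N\rho^{p-N}\to0 .
\]
Since also $\mathbf 1_{\Omega\setminus O_k}\nabla w_k\wto\nabla w$, we obtain
\[
\liminf\int_{O_k}|\nabla w_k|^p\ge\int V|w|^p,\qquad\liminf\int_{\Omega\setminus O_k}|\nabla w_k|^p\ge\int|\nabla w|^p .
\]
Now $w_k$ minimizes $\frac1p\int|\nabla z|^p-\lambda(v_k)\int J(v_k)z$ over $z\in W_0^{1,p}(\Omega_k)$. Comparing with \eqref{eq:limsup}, we see that $w=\Phi_{\Omega,V}(v)$ and that both lower limits are limits, with equality. By uniform convexity, $\mathbf 1_{\Omega\setminus O_k}\nabla w_k\to\nabla w$ in $L^p$.
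\end{proof}

\begin{lem}\label{lem:perf}
Let $V$ and $\Omega_k$ be as in Lemma \ref{lem:CM}. Let $\U$ be an $R$-block for $(\Omega,V)$ in which no solution has a zero on $\supp V$. Then $\U$ is an $R$-block for $(\Omega_k,0)$ when $k$ is large.
\end{lem}

\begin{proof}
By (K6), it suffices to consider solutions $u_k$ for $(\Omega_k,0)$ that tend in $L^q$ to a solution $u\in\U$, and to show that they are $R$-pinnable for large $k$. Passing to a subsequence, we may assume that $u_k\to u$ and $\nabla u_k\to\nabla u$ a.e.

Choose $\delta>0$ such that $|u|>3\delta$ on $\supp V$ and $\nabla u\ne0$ on $L=\{x\in\overline\Omega:|u|\le3\delta\}$. The new holes stay away from $L$. So, by (K3), $u_k\to u$ in $C^1$ on a neighborhood of $L$ in $\overline\Omega$.

\emph{Regularity.} Let $G_\pm=\{\pm u>\delta\}$. For large $k$ we have $u_k>0$ near $\partial G_+$. Hence $z_k=(u_k)_-\mathbf 1_{G_+}$ is a test function, and $\int|\nabla z_k|^p=\lambda(u_k)\int z_k^p$. Since $|\{z_k>0\}|\to0$, Poincar\'e's inequality forces $z_k=0$ for large $k$. Every component of $G_+\cap\Omega_k$ reaches $\partial G_+$, because $\Omega_k$ is connected. By (K4), $u_k>0$ in $G_+\cap\Omega_k$, and $\nabla u_k\ne0$ on the new spheres in $G_+$. The same argument applies to $-u_k$ in $G_-$. So $u_k$ is regular, $\Sigma_{u_k}\subset L$, and $\Sigma_{u_k}$ meets $R$.

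\emph{The second variation.} Let $\nu_3(u,m)>0$. Suppose that, along a subsequence, $Q_{u_k,m}\le0$ on the span of three functions that are orthonormal in $L^2(\Omega_k,|u_k|^{p-2}dx)$. Let $\phi_k$ be a combination of them with fixed coefficients. Then $\int|\nabla u_k|^{p-2}|\nabla\phi_k|^2\le C$. So $\phi_k$ is bounded in $H^1$ near $L$ and, by H\"older's inequality, in $W^{1,p}_0(\Omega)$. We may assume that the three functions converge weakly in these spaces and a.e. Let $\phi$ be the limit of $\phi_k$. By Lemma \ref{lem:lsc}, $\phi\in H_u$.

Take $\chi\in C_c^\infty(G_+\cup G_-;[0,1])$ equal to $1$ on $\{|u|\ge2\delta\}$. On $\supp\nabla\chi$, $|\nabla u_k|$ is bounded away from zero. So Lemma \ref{lem:log}, applied to $\pm u_k$ and $\chi\phi_k$ in $G_\pm\cap\Omega_k$, shows that $\chi^2|u_k|^{p-2}\phi_k^2$ is bounded in $L^{N/(N-1)}$. We use Vitali's theorem for this part, and (K1) for the remaining part, which is supported in $L$. This gives
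\[
\int_{\Omega_k}|u_k|^{p-2}\phi_k^2\to\int_\Omega|u|^{p-2}\phi^2 .
\]
Hence the limits $\phi$ form a three-dimensional space.

Now write $Q_{u_k}(\phi_k)$ and $Q_u(\phi)$ as in Lemma \ref{lem:picone}, with this $\chi$. The last three terms converge, and so does $\int m\phi_k^2\,d\sigma_{u_k}$. The second term is lower semicontinuous by Lemma \ref{lem:lsc}. So is the first one. Indeed, its integrand is nonnegative, and
\[
\nabla\phi_k-\phi_k\nabla u_k/u_k\wto\nabla\phi-\phi\nabla u/u\quad\text{in }L^1(E)
\]
on every set $E\subset\supp\chi$ where $u_k$ and $\nabla u_k$ converge uniformly. By Egorov's theorem, such sets exhaust $\supp\chi$ up to a null set. Thus $Q_{u,m}\le0$ on a three-dimensional space, a contradiction.
\end{proof}

The set $R$ can be replaced by one of small capacity. The reason is that the second variation controls the $H^1$ norm, while $p<2$.

\begin{lem}\label{lem:thin}
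If $u$ is $R$-pinnable and $\eps>0$, then $u$ is $R'$-pinnable for some open set $R'\Subset R$ with $\capa(\overline{R'})<\eps$.
\end{lem}

\begin{proof}
Let $0\le m\in C_c(R)$ satisfy $\nu_3(u,m)>0$. Increasing $m$, we may assume that $\Gamma=\Sigma_u\cap\supp m$ is not empty. For small $d$, take a maximal $d$-separated set $\{x_j\}\subset\Gamma$. It has at most $Cd^{1-N}$ points. Fix $\kappa\in(p,2)$ and put
\[
r=d^\gamma,\qquad\frac{N-1}{N-p}<\gamma<\frac{N-1}{N-\kappa},\qquad R_d=\bigcup_jB_{2r}(x_j).
\]
Then $R_d\Subset R$ and $\capa(\overline{R_d})\le Cd^{1-N}r^{N-p}\to0$. Let $0\le m_d\in C_c(R_d)$ be equal to $r^{1-N}$ on the balls $B_r(x_j)$. We claim that $\nu_3(u,m_d)>0$ for small $d$.

Let $\|\phi\|_2=1$ and $Q_{u,m_d}(\phi)\le0$. Then $\|\phi\|_{H_u}\le C$ and $\int m_d\phi^2\,d\sigma_u\le C$. So the means $s_j$ of $\phi$ over $\Sigma_u\cap B_r(x_j)$ satisfy $\sum s_j^2\le C$. We apply (K5) in $B_{2d}(x_j)$, with the radii $r$ and $d$, and sum over $j$:
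\[
\int_\Gamma|\phi|^\kappa\,d\mathcal H^{N-1}\le Cd^{N-1}r^{\kappa-N}\int|\nabla\phi|^\kappa+Cd^{N-1}\sum_j|s_j|^\kappa
\le Cd^{N-1}r^{\kappa-N}+Cd^{(N-1)\kappa/2}.
\]
The right-hand side tends to zero. If the claim failed along a sequence $d\to0$, weak limits would give a three-dimensional space of functions vanishing on $\Gamma$ on which $Q_{u,m}=Q_u\le0$. This is impossible.
\end{proof}

\begin{pro}\label{pro:holes}
Let $R\subset\Omega$, let $V$ have compact support in $R$, and let $\U_1,\dots,\U_n$ be $R$-blocks for $(\Omega,V)$. For every $\eps>0$ there are a perforated annulus $\Omega'\subset\Omega$ and an open set $R'$ such that
\[
\Omega\setminus\Omega'\subset R,\qquad R'\Subset R\cap\Omega',\qquad\capa(\overline{R'})<\eps,
\]
and each $\U_i$ contains an $R'$-block for $(\Omega',0)$.
\end{pro}

\begin{proof}
By Lemma \ref{lem:sard}, we may assume that each $\U_i$ contains a nondegenerate solution $u_i$ of index $-1$. By Lemma \ref{lem:thin}, all the $u_i$ are $R''$-pinnable for some $R''\Subset R$ with $\capa(\overline{R''})<\eps$. Small balls $\mathcal B_i\subset\U_i$ around them are $R''$-blocks.

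We first move the potential off the nodal sets. Let $S_\delta$ be the $\delta$-neighborhood of $\bigcup_i\Sigma_{u_i}$. Fix $M$ so large that, for small $\delta$, $S_\delta$ occupies at most half of any cube of side $M\delta$. Take a grid of such cubes. In each cube $P$ that meets $S_\delta$, replace $V$ by
\[
\frac{\mathbf 1_{P\setminus S_\delta}}{|P\setminus S_\delta|}\int_PV .
\]
The new potential $V^\delta$ vanishes on $S_\delta$, is at most $2\|V\|_\infty$, and is supported in a fixed compact subset of $R$. It differs from $V$ only on a union $G_\delta\subset R$ of cubes, with $|G_\delta|\le C\delta$, and $V^\delta-V$ has mean zero on each of them. By Poincar\'e's inequality, for $\zeta\in C_c^\infty(\Omega)$,
\[
\Big|\int(V^\delta-V)J(u_i)\zeta\Big|\le C\delta\int_{G_\delta}\big(|\nabla\zeta|+|u_i|^{p-2}|\zeta|\big)
\le C\delta\Big(\delta^{1/q}+\big[\,|u_i|^{p-2}\mathbf 1_{G_\delta}\big]_0\Big)\|\nabla\zeta\|_{q'} .
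\]
By \eqref{eq:layer}, the bracket is at most $\sup_r\min\{Cr^{p-1},\,r^{1-N}\int_{G_\delta}|u_i|^{p-2}\}$, which tends to zero with $\delta$.

By Lemma \ref{lem:calm}, the solutions $v\in\mathcal B_i$ for $(\Omega,V^\delta)$ therefore satisfy $\|v-u_i\|_\infty=o(\delta)$. On the other hand, $|u_i|\ge c\delta$ on $\supp V^\delta$. So for small $\delta$ these solutions have no zero on $\supp V^\delta$, and the $\mathcal B_i$ are still $R''$-blocks by Lemma \ref{lem:stable}.

Lemma \ref{lem:perf} now gives $\Omega'$, with $\Omega\setminus\Omega'\subset R$, such that the $\mathcal B_i$ are $R''$-blocks for $(\Omega',0)$. The nodal sets of all solutions in them lie in one compact set $K\subset\Omega'$. Take an open set $O$ with $K\subset O\Subset\Omega'$, and put $R'=R''\cap O$. Multiplying each function $m$ by a cutoff in $C_c(O)$ equal to $1$ on $K$, we see that the $\mathcal B_i$ are $R'$-blocks.
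\end{proof}

\section{An uncountable spectrum}

It remains to find a first block.

\begin{lem}\label{lem:root}
There is a $D$-block for $(D,V)$, for some potential $V$ with compact support in $D$.
\end{lem}

\begin{proof}
\emph{A regular solution.} Let $h$ be the radial $p$-harmonic function in $D$ with boundary values $-2$ and $2$. Its gradient does not vanish. Given $L>1$, choose an odd $f\in C^1([-2,2])$ such that $J(f')$ is Lipschitz and nonincreasing on $[0,2]$ and constant near $0$ and near $2$, and
\[
f'(0)=L,\qquad f'=1\ \text{on }[\tfrac12,1],\qquad f(1)\le2,\qquad f(2)=0 .
\]
Then $f>0$ on $(0,2)$ and $f'(2)<0$. Let $u=cf(h)$ with $c>0$. The quotient
\[
\frac{\Delta_pu}{J(u)}=|\nabla h|^p\,\frac{(J(f'))'}{J(f)}(h)
\]
is bounded and does not depend on $c$. For large $c$, the function $V=\lambda(u)+\Delta_pu/J(u)$ is a potential, and $u$ is a regular solution for $(D,V)$. Its nodal set $\Sigma$ is a sphere.

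Let $\eta\in C_c^\infty(-1,1)$ be equal to $1$ on $[-\frac12,\frac12]$. Let $\phi=\eta(h)g(x/|x|)$, where $g$ ranges over a fixed three-dimensional space of smooth functions on the unit sphere. We have $f'\ge1$ on $[-1,1]$, $(V-\lambda(u))|u|^{p-2}=\Delta_pu/u\le0$, and $\int_0^{1/2}(J(f'))'/f\le-(L^{p-1}-1)/2$. Hence
\[
Q_u(\phi)\le c^{p-2}\big(C_1-C_2(L^{p-1}-1)\big)\|g\|_2^2 ,
\]
with $C_1,C_2>0$ independent of $L$ and $c$. We fix $L$ so large that $\nu_3(u,0)<0$.

\emph{This solution is $D$-pinnable.} Only the values of $m$ on $\Sigma$ matter, so we may consider constants $m=M$. Suppose that $\nu_3(u,M)\le0$ for all $M$. Letting $M\to\infty$, we obtain a three-dimensional space of functions that vanish on $\Sigma$ and satisfy $Q_u\le0$. Those with $\int J(u)\phi=0$ form a subspace of dimension at least two. For them, Lemma \ref{lem:picone} with $\chi=1$ shows that $\phi/u$ is constant on each side of $\Sigma$. But such functions with $\int J(u)\phi=0$ form a line. Hence $\nu_3(u,M)>0$ for large $M$.

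\emph{A form of Morse index three.} By continuity and Lemma \ref{lem:nu2}, there is $M_0>0$ with $\nu_2(u,M_0)<0=\nu_3(u,M_0)$. An element of $\ker Q_{u,M_0}$ that vanishes on $\Sigma$ lies in $\ker Q_{u,M}$ for every $M$, so it is zero. Thus this kernel has a basis $e=(e_1,\dots,e_n)$ that is orthonormal in $L^2(\sigma_u)$.

Take a common Lebesgue point $x_0\in\Sigma$ of the products $e_ie_j$, with $e(x_0)\ne0$. Let $\rho$ be a continuous approximation of the unit mass at $x_0$ with respect to $\sigma_u$, and put $m'=1-2|e(x_0)|^{-2}\rho$. If $\rho$ is concentrated enough, the matrix $(\int m'e_ie_j\,d\sigma_u)$ is close to a reflection, so it has one negative and $n-1$ positive eigenvalues. By first-order perturbation theory, for small $\eps>0$ the function $m=M_0+\eps m'$ is positive and $\nu_3(u,m)<0<\nu_4(u,m)$.

Extend $m$ to a nonnegative element of $C_c(D)$ and apply Proposition \ref{pro:index} with $i=3$. By Lemma \ref{lem:stable}, $\mathcal O_t$ is a $D$-block for $(D,V_t)$ when $t$ is small. By the same lemma, it remains one when $V_t$ is set to zero in a thin neighborhood of $\partial D$.
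\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{teo:main}]
Lemma \ref{lem:root} and Proposition \ref{pro:holes} give $\Omega_0$, $R_0\Subset\Omega_0$ and an $R_0$-block $\U_\emptyset$ for $(\Omega_0,0)$. Suppose that we have $2^n$ $R_n$-blocks for $(\Omega_n,0)$. We apply Proposition \ref{pro:split} to each of them in turn, and then Proposition \ref{pro:holes} to the $2^{n+1}$ resulting blocks. By induction we obtain decreasing perforated annuli $\Omega_n$, open sets $R_n\Subset\Omega_n$, and $R_n$-blocks $\U_\omega$ for $(\Omega_n,0)$, indexed by $\omega\in\{0,1\}^n$, such that
\begin{gather*}
\Omega_n\setminus\Omega_{n+1}\subset R_n,\qquad R_{n+1}\Subset R_n,\qquad\capa(\overline{R_n})<2^{-n},\\
\U_{\omega0}\cup\U_{\omega1}\subset\U_\omega,\qquad\overline{\lambda(\U_{\omega0})}\cap\overline{\lambda(\U_{\omega1})}=\emptyset .
\end{gather*}
Let $K=\bigcap_n\overline{R_n}$, a compact set of zero capacity, and put
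\[
\Omega=\bigcup_n\big(\Omega_n\setminus\overline{R_n}\big)=\Big(\bigcap_n\Omega_n\Big)\setminus K .
\]
This set is open. The set $D\setminus\Omega$ is compact and consists of $K$ and the removed balls. These balls are disjoint from each other and from $K$, and they accumulate only on $K$. Since $p>1$, we have $\mathcal H^{N-1}(K)=0$, so $D\setminus K$ is connected. A path in $D\setminus K$ meets finitely many of the balls and can be led around them. Hence $\Omega$ is connected.

Fix $\omega\in\{0,1\}^{\mathbb N}$, and let $\omega|n$ denote its first $n$ digits. Choose a solution $u_n\in\U_{\omega|n}$ for $(\Omega_n,0)$. The sequence $u_n$ is bounded in $W^{1,p}_0(D)\cap L^\infty$. By (K3), a subsequence converges to some $u$ in $L^q(D)$, weakly in $W_0^{1,p}(D)$, and in $C^1_{\rm loc}(\Omega)$. Thus
\[
-\Delta_pu=\lambda(u)J(u)\quad\text{in }\Omega .
\]
Also $u\ne0$, because each $\lambda(u_n)$ is at least the first eigenvalue of $D$.

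Take $\chi_n\in C_c^\infty(\R^N;[0,1])$ equal to $1$ near $\overline{R_n}$, with $\chi_n\to0$ in $W^{1,p}$. The functions $(1-\chi_n)u_n$ belong to $W^{1,p}_0(\Omega)$, are bounded there, and tend to $u$ in $L^p$. So $u\in W^{1,p}_0(\Omega)$, and $\lambda(u)$ is an eigenvalue of \eqref{eq:eig}.

This eigenvalue lies in $\overline{\lambda(\U_{\omega|n})}$ for every $n$. Therefore different sequences $\omega$ give different eigenvalues. The spectrum is an uncountable closed subset of $\R$, so it contains a Cantor set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:frac}]
Let $\Omega_n$ and $\U_\omega$ be as above, and take $\Lambda>\sup\lambda(\U_\emptyset)$. Fix $\sigma\in(1/p,1)$. We use two known facts \cite{BBM,BPS}. First,
\begin{equation}\label{eq:BBM}
\|w\|_{W^{\sigma,p}(\R^N)}^p\le CE_s(w)
\end{equation}
for $w$ vanishing outside $D$, uniformly for $s\le 1$ close to $1$. Second, in a bounded Lipschitz domain with zero exterior values, $E_s$ $\Gamma$-converges to $E_1$ in $L^p$ as $s\to1$.

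Let $\Phi^s(v)$ be the minimizer of $\frac1pE_s(w)-\lambda(v)\int J(v)w$ among functions vanishing outside $\Omega_n$. We have $q>N>N/(\sigma p)$. So, by \eqref{eq:BBM} and the truncation argument, $\Phi^s(v)$ is bounded in $W^{\sigma,p}\cap L^\infty$ in terms of $\|v\|_q$, uniformly in $s$. Together with $\Gamma$-convergence, this shows that $\Phi^s\to\Phi_{\Omega_n,0}$ in the sense of (K6).

Hence, for $s$ close to $1$, $\Phi^s$ has a fixed point $v$ in each of the $2^n$ blocks $\U_\omega$. A block does not contain $0$, so $v$ is an eigenfunction with eigenvalue $\lambda(v)<\Lambda$. These $2^n$ eigenvalues are distinct.

Finally, by \eqref{eq:BBM}, all functions $w$ vanishing outside $D$ with $\|w\|_p=1$ and $E_s(w)\le\Lambda$ lie in one compact symmetric subset of $L^p(D)\setminus\{0\}$, independent of $n$ and $s$. Its genus $k_0$ is finite. So at most $k_0$ Ljusternik--Schnirelmann eigenvalues lie below $\Lambda$.
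\end{proof}

\end{document}
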